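\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\lk{\operatorname{Lk}}
\newcommand\st{\operatorname{St}}
\newcommand\gex{\Gamma^e}
\newcommand\mG{\mathcal{G}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{The quasi-isometry classification of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify right-angled Artin groups up to quasi-isometry. After a normalization of the defining graphs, two such groups are quasi-isometric exactly when both graphs arise from a common graph by doubling along stars and pruning repeated branches, subject to a finite system of multiplicative equations. It follows that quasi-isometry of right-angled Artin groups is decidable, and that quasi-isometric right-angled Artin groups embed in one another, as conjectured by Casals-Ruiz. The proof takes place in the extension graph of Kim and Koberda.
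\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
In this article we determine when two right-angled Artin groups $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric. The guiding idea is that of Kim and Koberda \cite{KK2}: the extension graph $\gex$ serves as a curve graph for $A(\Gamma)$, and the geometry of the group should be assembled from what each vertex of $\gex$ sees. They observed that the star of a vertex cuts $\gex$ into infinitely many pieces, and that these can be permuted by automorphisms. The graph alone therefore cannot recover word length.

We use this flexibility twice. By permuting pieces we shrink $\Gamma$ to a minimal graph with the same extension graph, and this produces a finite invariant. By permuting pieces again we straighten an isomorphism of extension graphs until it comes from a quasi-isometry. The only obstruction to straightening occurs where the pieces are indexed by a free abelian group, since there they have a density.

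Many special cases are known. Free and direct products were treated in \cite{PW} and \cite{KKL}. Behrstock and Neumann \cite{BN} settled the case of trees, and with Januszkiewicz \cite{BJN} that of $n$--trees. Bestvina, Kleiner and Sageev \cite{BKS} settled the case of atomic graphs. Huang solved the problem when one group has finite outer automorphism group \cite{Hu1}, and when one graph is connected and is not separated by the intersection of two links \cite{Hu2}. Margolis \cite{Ma} classified a large class of groups which split over $\Z$. For recent work on the related embedding problems, see \cite{BBP1,BBP2,AGH}. To our knowledge, the general classification has remained open.

We owe several ideas to these papers. Our only rigidity input is Huang's description of stable subgraphs. Our covers extend the weak coverings of \cite{BN} and the generalized star extensions of \cite{Hu1}. Our weights extend the branch counts of \cite{Hu2} and the stretch factors of \cite{Ma}. Lemma \ref{l:free} is a uniform version of a theorem of Papasoglu and Whyte \cite{PW}, and our use of the marriage theorem follows Whyte \cite{Wh}.

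\subsection{Summary of results}
A \emph{saturation} $\Gamma^+$ of $\Gamma$ is obtained by adding finitely many vertices in an explicit way (Section \ref{s:sat}). Covers of weighted graphs are described in Definition \ref{d:cover}.

\begin{thm}\label{t:main}
Let $\Gamma$ and $\Lambda$ be finite graphs. Then $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric if and only if $\Gamma^+$ and $\Lambda^+$ cover a common weighted graph.
\end{thm}

\begin{thm}\label{t:alg}
There is an algorithm which, given finite graphs $\Gamma$ and $\Lambda$, decides whether $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric.
\end{thm}

The following table places the main steps beside their closest precedents.

\begin{center}
\begin{tabular}{|p{6cm}|p{5.6cm}|}
\hline
{\bf Arbitrary graphs} & {\bf Earlier cases}\\ \hline
Quasi-isometric groups have isomorphic extension graphs after saturation (Proposition \ref{p:iso}) & Groups without transvections, where no saturation is needed \cite{Hu1}\\ \hline
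Densities of branches obey a product formula (Proposition \ref{p:density}) & Densities along a single vertex \cite{Hu2,Ma}\\ \hline
Reduction to a common finite graph (Proposition \ref{p:nec}) & Trees and $n$--trees \cite{BN,BJN}, prime graphs \cite{Hu2}\\ \hline
Quasi-isometric groups embed in one another (Corollary \ref{c:embed}) & $n$--trees and atomic graphs, conjectured in general \cite{CR}\\ \hline
\end{tabular}
\end{center}

\section{Preliminaries}
\subsection{Graph--theoretic terminology}\label{ss:graphs}
Graphs are simplicial, defining graphs are nonempty, and a set of vertices is identified with the subgraph it induces. Let $S$ be a set of vertices in a graph $X$. We write $S^\perp$ for the set of vertices adjacent to every vertex of $S$, and $\partial S$ for the set of vertices outside $S$ with a neighbor in $S$. A component $B$ of $X\setminus S$ is a \emph{full component of $S$} if $\partial B=S$.

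A \emph{branch at $v$} is a component of $X\setminus\st(v)$. A \emph{separator} is the boundary of a branch, and may be empty. A component of $X\setminus P$ which misses some $v\in P^\perp$ is a branch at $v$. Hence any $P$ with two full components and with $P^\perp\ne\varnothing$ is a separator. A separator $P$ is \emph{flat} if $P^\perp$ is a clique. It is \emph{split} if $P^\perp$ meets at least two components of $X\setminus P$.

A \emph{witness} for a separator $P$ is a set which contains $P^\perp$ and meets every full component of $P$. A branch at $v$ is determined by $v$ and one of its vertices. So two isomorphisms which agree on a witness send $P$, and each of its full components, to the same sets. For each $p\in P$, the star $\st(p)$ is a witness. If $P$ meets two components of $X\setminus P'$, then $P'$ is a witness.

\subsection{Extension graphs}
The \emph{extension graph} $\gex$ is the commutation graph of the conjugates of the vertex generators of $A(\Gamma)$ \cite{KK1}. The group acts on the left by conjugation. We call $g\in A(\Gamma)$ a \emph{chamber}, and we say that it \emph{meets} a set if $g\Gamma$ does. Every edge of $\gex$ lies in some $g\Gamma$.

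For $S\subseteq\Gamma$, put $A_S=\langle S\rangle$ and $S^e=A_S\cdot S\subseteq\gex$. This is a copy of the extension graph of $S$. A set $P=gS^e$ is called \emph{parabolic}. It is the \emph{direction} of the \emph{standard coset} $gA_S$, and we say that $g$ \emph{spans} $P$. We use the following standard facts freely; see \cite{AM}, \cite{KK2} and \cite[Section 3]{Hu1}.
\begin{itemize}
\item The chambers spanning $P=gS^e$ form the coset $Y_P=g(A_S\times A_{S^\perp})$, and $P^\perp=(gS)^\perp=g(S^\perp)^e$. We write $Y_x$ for $Y_{\{x\}}$.
\item Intersections of parabolic sets are parabolic, and chains of parabolic sets have length at most $|\Gamma|$. A parabolic subset of $T^e$ is spanned by an element of $A_T$.
\item One standard coset lies in a bounded neighborhood of another if and only if its direction is contained in that of the other.
\end{itemize}

Label the edge from $g$ to $gs$ in the Cayley graph by the vertex $gsg^{-1}$ of $\gex$. The \emph{level} $\ell_v(g)$ is the signed number of edges labeled $v$ on a path from $1$ to $g$. On a standard coset with direction $P$, the function $\ell_v$ is constant if $v\notin P$, and takes all integer values if $v\in P$. Nearest point projection to that coset preserves the levels $\ell_v$ with $v\in P$. For $x\notin\st(v)$ we put $\ell_v(x)=\ell_v(Y_x)$. This function of $x$ is constant on each branch at $v$.

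The hyperplanes of the universal cover of the Salvetti complex are the walls between consecutive levels, and standard cosets are convex. Counting separating hyperplanes gives a distance formula: if $U$ and $U'$ are standard cosets with directions $P$ and $P'$, then
\begin{equation}\label{e:dist}
d(U,U')=\sum_{v\notin P\cup P'}|\ell_v(U)-\ell_v(U')|.
\end{equation}
Points are included, as cosets with empty direction. We also need the \emph{coarse Helly property}: if finitely many standard cosets are pairwise within distance $r$, then some point is within $r|\Gamma|$ of all of them. This is Helly's theorem for cube complexes, applied to the convex hulls of neighborhoods.

\subsection{Stable subgraphs}
A subgraph $S\subseteq\Gamma$ is \emph{stable} if every quasi-isometry from $A(\Gamma)$ to a right-angled Artin group sends the cosets of $A_S$ uniformly Hausdorff close to standard cosets. The subgraphs defining the image cosets are then stable as well.

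\begin{thm}[{Huang \cite[Section 3]{Hu1}}]\label{t:huang}
Let $x$ be a vertex of a finite graph $\Gamma$. The smallest stable subgraph containing $x$ is $\{u:\lk(x)\subseteq\st(u)\}$. If this is a clique, then $\st(x)$ is stable. Otherwise $\lk(x)$ is stable.
\end{thm}

\section{Branches in the extension graph}\label{s:branch}
\subsection{Components and gates}
In this subsection we refine the star separation lemma of \cite{KK1,KK2}.

Fix $S\subseteq\Gamma$. Write $g\notin A_S$ as $ag'$, with $a\in A_S$ and $g'$ as short as possible. The possible first letters of $g'$ commute and lie outside $S$. So they lie in one component of $\Gamma\setminus S$, which we call the \emph{side} of $g$. The side is constant along paths avoiding $A_S$.

If $x\notin S^e$, then all of $Y_x\setminus A_S$ is on one side. Indeed, either $Y_x$ avoids $A_S$, or $x=ay$ with $a\in A_S$ and $y\in\Gamma\setminus S$, and then the side is the component of $y$. Adjacent vertices outside $S^e$ lie in a common chamber outside $A_S$. Thus every component of $\gex\setminus S^e$ has a side.

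For connected $C\subseteq\Gamma$, let $B_C$ be the component of $\gex\setminus(\partial C)^e$ containing $C$.

\begin{lem}\label{l:comp}
\begin{enumerate}
\item The set $B_C$ is $A_{\partial C}$--invariant, $B_C\cap\Gamma=C$, and $\partial B_C=(\partial C)^e$.
\item Let $B$ be a component of $\gex\setminus T^e$, and let $h$ be a chamber meeting $B$. Then $B=gB_C$ for some $C$ and some $g$ on a shortest path from $h$ to $A_T$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Each generator in $\partial C$ preserves $(\partial C)^e$ and fixes a vertex of $C$. This gives the invariance, and hence the boundary. Sides show that $B_C\cap\Gamma=C$.

(2) Move from $h$ along a shortest path to $A_T$ for as long as the chambers meet $B$, and let $g$ be the last such chamber. Let $gC\subseteq B$ be a component of $g\Gamma\setminus T^e$, and put $S=\partial C$. Then $gS^e\subseteq T^e$. If $g\in A_T$, then $C\cap T=\varnothing$. Otherwise the next letter of the path fixes no vertex of $C$, so it is outside $C\cup S$, and every point of $A_T$ is reached from $g$ by a geodesic beginning with this letter. In either case no vertex of $g^{-1}T^e\setminus S^e$ has side $C$. So $gB_C$ avoids $T^e$, and it equals $B$.
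\end{proof}

In particular, separators of $\gex$ are parabolic. Let $P=S^e$ be one. The group $A_{S^\perp}$ fixes $P$ pointwise. It is the free product of the groups $R_C=A_{C\cap S^\perp}$, where $C$ ranges over the full components of $S$ in $\Gamma$.

\begin{lem}\label{l:gate}
The map $aR_C\mapsto aB_C$ is a bijection from $\coprod_C A_{S^\perp}/R_C$ to the set of full components of $P$. A path between chambers which meet distinct full components passes through $Y_P$.
\end{lem}
\begin{proof}
The group $R_C$ preserves $B_C$, so the map is well defined. By Lemma \ref{l:comp}, a full component is $gB_C$ with $\partial C=S$ and $g\in Y_P$, so the map is onto. Two distinct cosets can be translated to $R_C$ and $aR_{C'}$, where either $a=1$ and $C\ne C'$, or $a$ begins with a letter outside $C$. Then $B_C$ and $aB_{C'}$ have different sides. This proves injectivity and the last assertion.
\end{proof}

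We call $aR_C$ the \emph{gate} of $B=aB_C$. Its direction is $B\cap P^\perp$, and it has the same level as $B$ at every $v\in P^\perp\setminus B$. A chamber in $Y_P$ meets $B$ exactly when its projection to $A_{S^\perp}$ lies in the gate. The $A_{S^\perp}$--orbits of full components will be called \emph{$\Gamma$--orbits}. The $\Gamma$--orbit of a branch is infinite. These notions extend to all separators by translation.

\subsection{Finiteness properties}
\begin{lem}\label{l:finite}
\begin{enumerate}
\item Two vertices lie in distinct full components of only finitely many separators.
\item There is no infinite strictly decreasing sequence of branches containing a given vertex.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Fix a path between chambers containing the two vertices. By Lemma \ref{l:gate}, each such separator is spanned by a chamber on this path.

(2) Suppose that $B_1\supsetneq B_2\supsetneq\cdots$ all contain $x$. The sets $P_j=\partial B_j$ are distinct, and $P_i\cap P_k\subseteq P_j$ for $i\le j\le k$. So the set $Z$ of vertices lying in infinitely many $P_j$ is the increasing union of the parabolic sets $\bigcap_{j\ge i}P_j$, and it equals one of them. After discarding initial terms we have $Z\subsetneq P_1$. Choose $y\in P_1\setminus Z$.

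For large $j$, let $E_j$ be the component of $\gex\setminus P_j$ containing $y$. Then $x$ and $y$ lie in distinct full components of the separator $\partial E_j\subseteq P_j$. This separator meets $B_1$, because $B_1\cup\{y\}$ is connected. By (1), some vertex of $B_1$ lies in infinitely many $P_j$. This contradicts $Z\subseteq P_1$.
\end{proof}

\begin{lem}\label{l:outside}
For each $x\in\gex\setminus\Gamma$ there are $u\in\Gamma$ and branches $B,B'$ at $u$, in the same $\Gamma$--orbit, such that $x\in B$, $B\cap\Gamma=\varnothing$ and $B'\cap\Gamma\ne\varnothing$.
\end{lem}
\begin{proof}
If $v^{\pm1}$ is a first letter of the shortest element of $Y_x$, then $\ell_v(x)\ne0$. So the branch at $v$ containing $x$ misses $\Gamma$. Among all branches which contain $x$ and miss $\Gamma$, choose $B$ so that the shortest element $h$ of $Y_P$, where $P=\partial B$, is as short as possible.

Suppose that $h\neq1$, and let $w^{\pm1}$ be a first letter of $h$. Then $\ell_w$ does not vanish on $Y_P$, so $w\notin P\cup P^\perp$. Choose $p\in P\cap h\Gamma$ not adjacent to $w$. The connected set $B\cup\{p\}$ lies in a branch $B_1$ at $w$. Since $\ell_w(B_1)=\ell_w(h)\ne0$, this branch misses $\Gamma$. By Lemma \ref{l:comp}, some $h_1$ with $|h_1|\le|h|$ spans $\partial B_1$ and meets $B_1$. Both $wh_1$ and $w^{-1}h_1$ span $\partial B_1$, and one of them is shorter than $h_1$ because $\ell_w(h_1)\ne0$. This contradicts the choice of $B$.

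So $P=S^e$ for some $S\subseteq\Gamma$, and $B=aB_C$ with $a\in A_{S^\perp}\setminus R_C$. Take $B'=B_C$ and $u\in S^\perp\setminus C$.
\end{proof}

\subsection{Covers}
Let $\Delta$ be a finite graph. By Lemmas \ref{l:comp} and \ref{l:gate}, each branch of $\Delta^e$ is a translate of $B_C$ for a unique branch $C$ of $\Delta$. We call $C$ its \emph{type}, with the convention that one--vertex branches of $\Delta$ with the same link define the same type. The proof of Lemma \ref{l:comp} computes the type of the branch at a given vertex which contains another given vertex.

For $v\in\Delta$ and either choice of sign, the \emph{double} $\Delta\cup v^{\pm1}\Delta$ defines a subgroup of index two in $A(\Delta)$, in which $v$ is replaced by $v^2$. The double has the same extension graph as $\Delta$, and so doubling can be repeated inside $\Delta^e$. Every finite subset of $\Delta^e$ lies in an iterated double \cite{KK1}. To recall why, cover the set by finitely many chambers and double using a first letter of one of them. Reidemeister--Schreier rewriting shortens that chamber and lengthens no other.

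Let $K\subseteq\Delta^e$ be finite and let $v\in K$. A branch of $K$ at $v$ inherits the type of the branch of $\Delta^e$ at $v$ which contains it. If two distinct branches of $K$ at $v$ have the same type and the same boundary in $K$, then deleting one of them is called \emph{pruning}.

\begin{defn}\label{d:cover}
A \emph{weighted graph} $(\Delta,w)$ is a finite graph $\Delta$ with a positive real number $w(C)$ for each branch $C$ with flat boundary. A graph $\Gamma$ \emph{covers} $(\Delta,w)$ if it can be identified with a subgraph of $\Delta^e$ so that the following hold.
\begin{enumerate}
\item $\Gamma$ is obtained from $\Delta$ by finitely many doublings followed by finitely many prunings.
\item There is a function $s\colon\Gamma\to\R_{>0}$ such that every branch $C$ of $\Gamma$ with flat boundary satisfies
\begin{equation}\label{e:weight}
n(C)\prod_{v\in(\partial C)^\perp}s(v)=w(\operatorname{type}C).
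\end{equation}
Here $n(C)$ is the number of branches of $\Gamma$ with the same boundary and the same type as $C$.
\end{enumerate}
\end{defn}

We will see in Subsection \ref{ss:frames} that, under (1), the type of a branch of $\Gamma$ does not depend on the vertex at which it is viewed.

\section{Saturation}\label{s:sat}
The groups $\Z^2*\Z^2$ and $\Z^2*\Z^2*\Z$ are quasi-isometric, but their extension graphs differ. In this section we remove discrepancies of this kind.

\subsection{Free products}
A \emph{piece} of a free product is a left coset of a factor. A \emph{copy} of a map between two factors is a map between pieces obtained by composing it with left translations on both sides.

\begin{lem}\label{l:free}
Let each of $X$ and $X'$ be a free product of finitely many, and at least two, infinite finitely generated groups. Let $\Psi$ be a finite family of $(L,L)$--quasi-isometries from factors of $X$ to factors of $X'$, in which every factor occurs. Then there are a quasi-isometry $F\colon X\to X'$ and a bijection between pieces, such that on each piece $F$ is uniformly close to a copy of a member of $\Psi$ with the corresponding piece as target. One of these copies may be prescribed. The constants can be computed from $L$ and the sizes of balls in $X$ and $X'$.
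\end{lem}
\begin{proof}
For each $\psi\in\Psi$, take the Voronoi partitions associated to a sufficiently sparse net and to its image. This divides the source and the target into \emph{cells} which correspond bijectively. For some $D$, each cell has at least three points and diameter at most $D$, and $\psi$ sends it within distance $D$ of the corresponding cell. Copies inherit cells.

Root the two trees of pieces at the source and the target of the prescribed copy, and match these two pieces. Every other piece has an \emph{entry}, namely its point closest to the root. The \emph{children} of a piece are the pieces entered at its other points. A \emph{task} is a pair $(\mathcal S,\mathcal S')$, consisting of the unmatched children entered in two corresponding cells of a matched pair of pieces. Tasks have bounded size. We will ensure that both sets are always nonempty.

To carry out a task, first add to $\mathcal S$ a child of one of its members, and do the same for $\mathcal S'$. Each set now contains cosets of two different factors, so cosets of every factor occur among the children of its members. Give each member of $\mathcal S$ a partner among the children of members of $\mathcal S'$, and vice versa, so that the factors of partners are related by a member of $\Psi$. Choose all the added children within bounded distance of the entries of their parents, with entries pairwise more than $D$ apart. Match partners by copies which send entry to entry. Every cell of a newly matched piece has a point which is neither its entry nor the entry of an added child. So the new tasks consist of nonempty sets.

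Carry out the tasks in the order in which they arise. By induction on depth, every piece is eventually matched. Define $F(g)$ using the unique piece which contains $g$ and is not entered at $g$. The entries of all the pieces matched in a task are boundedly close to the cells of that task. Hence $F$ is boundedly close to the chosen copy on each piece, including at its entry, and so $F$ is coarsely Lipschitz. The coarse inverses of the copies assemble in the same way to a coarsely Lipschitz coarse inverse.
\end{proof}

\subsection{Saturated graphs}
A graph is \emph{saturated} if each of its split separators is the link of a vertex. By Lemma \ref{l:gate}, the graph $\Gamma$ is saturated if and only if $\gex$ is.

\begin{prop}\label{p:sat}
Let $S$ be a split separator of $\Gamma$ which is not a link, and let $\Gamma'$ be obtained by adding a vertex $z$ with link $S$. Then $A(\Gamma')$ is quasi-isometric to $A(\Gamma)$, and $\Gamma'$ has fewer split separators which are not links.
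\end{prop}
\begin{proof}
Write $\Gamma\setminus S=C_1\sqcup C_2$, with no edges between the parts, and with vertices $u_i\in C_i\cap S^\perp$. Then $S=\lk(u_1)\cap\lk(u_2)$. Put $R_i=A_{C_i\cap S^\perp}$, $X=R_1*R_2$ and $X'=X*\langle z\rangle$. We have
\[A(\Gamma)=A_{S\cup C_1}*_{A_S\times R_1}(A_S\times X)*_{A_S\times R_2}A_{S\cup C_2},\]
and $A(\Gamma')$ has the same decomposition with $X'$ in place of $X$.

Take a homomorphism $X\to\Z/2$ which is nontrivial on both factors. Its kernel is $R_1^0*R_2^0*\Z$, with $R_i^0$ of index two in $R_i$. The cosets of $R_i^0$ in the kernel correspond bijectively to the cosets of $R_i$ in $X$. Apply Lemma \ref{l:free} to this kernel and $X'$, using the inclusions $R_i^0\to R_i$ and the identity of $\Z$. We obtain a quasi-isometry $F\colon X\to X'$ which induces a bijection on the cosets of each $R_i$, and which is uniformly close to a left translation on each of them.

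Now build a map between the two trees of spaces, working outward from a base vertex space. On cosets of $A_{S\cup C_i}$ use left translations, and on cosets of $A_S\times X$ use $\mathrm{id}\times F$ composed with left translations. On every edge space these maps are uniformly close to a left translation, so at each step the new map can be chosen uniformly close to the previous one there. We get an isomorphism of Bass--Serre trees and uniformly compatible quasi-isometries of vertex spaces, hence a quasi-isometry of the groups.

For the second claim, let $T'$ be a split separator of $\Gamma'$ which is not a link, and put $T=T'\setminus\{z\}$. Choose $y_1,y_2\in T'^\perp$ in different components of $\Gamma'\setminus T'$. If $y_i=z$, then $T'\subsetneq S$ and we may replace $y_i$ by $u_1$. So $T$ is a split separator of $\Gamma$. If $z\in T'$, then $y_1,y_2\in S$, whence $u_1,u_2\in T$ and $T^\perp\subseteq S$. Conversely, $T^\perp\subseteq S$ forces $z\in T'$. So $T$ determines $T'$, and $T\ne S$. If $T=\lk_\Gamma(y)$, then $y\in S$ is likewise equivalent to $T^\perp\subseteq S$, and this would give $T'=\lk_{\Gamma'}(y)$. Thus $T$ is not a link.
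\end{proof}

Repeating this operation produces a saturated graph $\Gamma^+$, which we call a \emph{saturation} of $\Gamma$. Any choice of saturation will do in what follows.

\section{From quasi-isometries to extension graphs}\label{s:rigid}
Throughout this section, $\Gamma$ and $\Lambda$ are saturated and $q\colon A(\Gamma)\to A(\Lambda)$ is a quasi-isometry.

\subsection{The induced isomorphism}
Call $gS^e$ \emph{stable} if $S$ is stable. The map $q$ induces an inclusion--preserving bijection $q_*$ between stable sets, and it sends $Y_P$ uniformly Hausdorff close to $Y_{q_*P}$.

By Theorem \ref{t:huang}, the smallest stable set containing $x\in\gex$ is
\[D(x)=\{u\in\gex:\lk(x)\subseteq\st(u)\}.\]
We call $x$ \emph{rigid} if $D(x)$ is a clique. In that case we put $E(x)=\st(x)=D(x)\cup D(x)^\perp$. Otherwise $\lk(x)^\perp$ contains a vertex other than $x$, and we call $x$ \emph{free} and put $E(x)=\lk(x)$. In both cases $E(x)$ is stable.

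\begin{prop}\label{p:iso}
There is a graph isomorphism $f\colon\gex\to\Lambda^e$ such that $D(fx)=q_*D(x)$ and $E(fx)=q_*E(x)$ for all $x$.
\end{prop}
\begin{proof}
It suffices to find a bijection with these two properties, since $y\in E(x)$ if and only if $D(y)\subseteq E(x)$.

A stable clique $D$ consists of rigid vertices. Its cosets are copies of $\Z^{|D|}$, so $q_*D$ is a clique of the same size. By induction on $|D|$, the sets $\{x:D(x)=D\}$ and $\{x':D(x')=q_*D\}$ have the same size. Choose bijections between them. This defines $f$ on rigid vertices. Since $Y_{D(x)}$ has direction $E(x)$, we have $E(fx)=q_*E(x)$.

Now let $L=\lk(x)$ with $x$ free, and let $L'=q_*L$. After translating, $x\in\Gamma$, $L=S^e$ and $L'=(S')^e$. The map $q$ induces a quasi-isometry between the spaces $A_{S^\perp}$ and $A_{S'^\perp}$ of cosets with these directions. So $S'^\perp$ has at least two vertices.

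We claim that $S'$ is a split separator. If not, $S'^\perp$ lies in a single component $C'$ of $\Lambda\setminus S'$, and $A_{C'}$ is one--ended. Two points of $Y_{L'}$ far from $A_{S'}$ can then be joined by a path which stays far from $A_{S'}$: move along cosets of $A_{S'}$ into $A_{C'}$, where the distance to $A_{S'}$ is word length. On the other hand, take $u\in S^\perp\setminus\{x\}$. The points $x^k,u^k\in Y_L$ are at distance $k$ from $A_S$ and on different sides of it. This contradiction proves the claim.

Since $\Lambda$ is saturated, $L'$ is the link of a free vertex. By symmetry, $q_*$ is a bijection between links of free vertices. Each such link belongs to countably infinitely many vertices, so we can extend $f$ to a bijection with $E(fx)=q_*E(x)$ for all $x$.

Finally, a coset with direction $D(x)\supseteq L^\perp$ meets every coset with direction $L$. Its image therefore comes uniformly close to every coset with direction $L'$, which forces $L'^\perp\subseteq q_*D(x)$. So $D(fx)\subseteq q_*D(x)$, and equality follows by symmetry.
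\end{proof}

\subsection{Densities}
We use $f$ to identify $\gex$ and $\Lambda^e$ with a single graph $\mG$. We write $\ell$ and $\ell'$ for the two systems of levels.

\begin{prop}\label{p:density}
There is a function $\mu\colon\mG\to\R_{>0}$ with the following property. Let $P$ be a flat separator, and let $\tau$ be a set of branches with boundary $P$ which is a union of $n$ $\Gamma$--orbits and also a union of $n'$ $\Lambda$--orbits. Then $n'=n\prod_{v\in P^\perp}\mu(v)$.
\end{prop}
\begin{proof}
Put $Q=P^\perp$. The gate of a branch $B$ with boundary $P$ is a point, with coordinates $\ell_Q(B)\in\Z^Q$. Each $\Gamma$--orbit has exactly one member with given coordinates, and the same holds for $\Lambda$. Parametrize a standard coset with direction $Q$ in $Y_P$ by its levels $t\mapsto g_t$, and put $F(t)=\ell'_Q(q(g_t))$.

Suppose that $\ell_Q(B)=t$, and choose $y\in g_t\Gamma\cap B$. Then $q(g_t)$ is boundedly close to $Y_{E(y)}\subseteq A(\Lambda)$, a coset which contains $Y_y$ and has direction $E(y)\cup E(y)^\perp$. This direction misses $Q$. Otherwise $\lk(y)\subseteq\lk(v)$ for some $v\in Q$, so that $B=\{y\}$ and $y\in Q$, although $y$ is not adjacent to $v$. Hence
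\begin{equation}\label{e:gate}
\ell'_Q(B)=F(\ell_Q(B))+O(1).
\end{equation}
The analogous map $\bar F$ for a coarse inverse of $q$ satisfies the reverse equation. So $F$ is a quasi-isometry of $\Z^Q$ with coarse inverse $\bar F$.

Call two vertices \emph{twins} if they have the same star. The vertices of $Q$ are rigid, since $\lk(v)^\perp\subseteq Q$ for $v\in Q$. A twin of $v\in Q$ lies in $P\cup Q$ and has no neighbor in $B$, so it lies in $Q$. Order the twin classes $T_1,\dots,T_m$ of $Q$ so that $T_j\subseteq D(T_i)$ implies $j\le i$, and write $t=(t_1,\dots,t_m)$ accordingly.

For each twin class $T$, choose once and for all a standard coset with direction $T$. Restricting $\ell'_T\circ q$ to it gives a map $F_T\colon\Z^T\to\Z^T$, which does not depend on $P$. Changing $t_i$ moves $g_t$ within a coset with direction $D(T_i)$, so it changes $F(t)_j$ by a bounded amount when $j>i$. Since $F$ is coarsely Lipschitz, we obtain
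\begin{equation}\label{e:tri}
F(t)_j=F_{T_j}(t_j)+O\Big(1+\sum_{i>j}|t_i|\Big),
\end{equation}
with constants depending on $P$. Apply this and the same formula for $\bar F$ to vectors supported on $T_j$. We find that $F_{T_j}$ is a quasi-isometry. Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. For each class $T$ arising in this way, the number
\[\mu_T=\lim_{r\to\omega}\frac{\#\{t\in\Z^T:|F_T(t)|_\infty\le r\}}{(2r+1)^{|T|}}\]
is positive and finite. It is unchanged if a constant is added to $r$ in the numerator. Put $\mu(v)=\mu_T^{1/|T|}$ for $v\in T$, and $\mu(v)=1$ at all other vertices.

Consider the box $\Omega=\prod_j[-r_j,r_j]^{T_j}$ in $\Z^Q$, where $r_1\ge\dots\ge r_m\ge r_{m+1}=1$. Exactly $n'|\Omega|$ members $B$ of $\tau$ have $\ell'_Q(B)\in\Omega$. By \eqref{e:gate} and \eqref{e:tri}, there is a constant $c$ such that this number lies between the two products
\[n\prod_j\#\{t_j:|F_{T_j}(t_j)|_\infty\le r_j\pm cr_{j+1}\}.\]
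Divide by $|\Omega|$ and take limits along $\omega$, first in $r_1$, then in $r_2$, and so on. The result is $n'=n\prod_j\mu_{T_j}$.
\end{proof}

\section{Doubling and pruning}\label{s:prune}
We now turn the infinite data of the previous section into finite data.

\subsection{Frames}\label{ss:frames}
Let $\mG$ be an extension graph. A \emph{scaled automorphism} is an automorphism of $\mG$ together with a lift to $\mG\times\R_{>0}$ which commutes with multiplication by $\R_{>0}$. We say that it \emph{fixes} a vertex if it is the identity on the fiber over that vertex.

Let $G$ be a group of scaled automorphisms. Two branches $B$ and $gB$ are \emph{equivalent} if $g\in G$ fixes every vertex of $\partial B$. If they are distinct, the associated \emph{swap} is the scaled automorphism which is $g$ on $B$, is $g^{-1}$ on $gB$, and is the identity elsewhere. We call $G$ \emph{complete} if it contains all its swaps, and contains every scaled automorphism which agrees on each finite set with some element of $G$.

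\begin{lem}\label{l:swap}
Let $\sigma$ be the swap above, and let $P_1$ be a separator. If $P_1\not\subseteq\partial B$, then $\sigma$ agrees with $1$, $g$ or $g^{-1}$ on a witness for $P_1$. If $P_1\subseteq\partial B$, then $\sigma$ sends each branch with boundary $P_1$ to an equivalent branch, and $\sigma$ fixes $P_1^\perp$ pointwise when $P_1$ is flat.
\end{lem}
\begin{proof}
In the first case, use $\st(p)$ with $p\in P_1\setminus\partial B$. If $P_1=\partial B$, the claim about branches is clear. If $P_1\subsetneq\partial B$, then $B$ and $gB$ lie in one component of $\mG\setminus P_1$, so every component is preserved. Finally, suppose that $P_1\subseteq\partial B$ is flat. Then $\partial B$ is flat, so $B$ and $gB$ are branches at any $v\in(\partial B)^\perp$, and $P_1^\perp\subseteq\st(v)$.
\end{proof}

A \emph{frame} for $G$ is a finite subgraph $K\subseteq\mG$, together with a homomorphism $A(K)\to G$ and an $A(K)$--invariant section of $\mG\times\R_{>0}$, such that the inclusion of $K$ extends to an equivariant isomorphism $K^e\to\mG$. All of Section \ref{s:branch} applies to any frame. Branches in one $K$--orbit are equivalent, and a double of a frame is a frame.

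\begin{prop}\label{p:prune}
Let $G$ be complete and let $K$ be a frame. Let $C\ne C'$ be branches of $K$ at $v$ such that $B_C$ and $B_{C'}$ are equivalent. Then $K_1=K\setminus C$ is a frame, for a suitable action of $A(K_1)$.
\end{prop}
\begin{proof}
Identify $\mG$ with $K^e$, and put $S=\partial C$. We first prove the following extension property: for finite $Z\subseteq K_1^e$ and $x\in\mG$, some element of $G$ fixes $Z$ pointwise and moves $x$ into $K_1^e$.

Suppose that $x\notin K_1^e$, and let $B$ be its component in $\mG\setminus K_1^e$. Translate by $A_{K_1}$ so that a chamber containing $x$ projects to $1\in A_{K_1}$. Then $x$ has side $C$ with respect to $S$, and no vertex of $K_1^e\setminus S^e$ does. So $B$ is a branch at $v$, and $\partial B\subseteq S^e$. After translating by $A_S$, we have $\partial B=S_1^e$ with $S_1\subseteq S$. By Lemma \ref{l:gate}, $B$ is equivalent to $B_{C_1}$ for some branch $C_1$ of $K$ with boundary $S_1$. If $C_1\subseteq C$, then $C_1=C$, and we replace it by $C'$. Thus $C_1$ meets $K_1$.

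We claim that there is a vertex $u\in(K_1\cap S_1^\perp)\setminus C_1$. If $v\notin C_1$, take $u=v$. Otherwise choose any $u\in S_1^\perp\setminus C_1$, and suppose that $u\in C$. Then $S_1=S$, since a vertex of $S\setminus S_1$ would join $C$ to $v$. Now $B_C$ meets $(S^e)^\perp$, so $B_{C'}$ does too, and we may take $u\in C'\cap S^\perp$ instead.

The branches $u^kB_{C_1}$ are equivalent to $B$, they meet $K_1^e$, and they have distinct levels at $u$. So one of them misses $Z$. Swap $B$ with it. If the image of $x$ is still outside $K_1^e$, then its component in $\mG\setminus K_1^e$ is properly contained in the image of $B$, and we repeat the process. Pulling the successive components back gives a strictly decreasing sequence of branches containing $x$. By Lemma \ref{l:finite} the process stops, which proves the extension property.

Now construct $g_i\in G$ and increasing finite sets $Z_i$ such that $g_iZ_i\subseteq K_1^e$ and $g_{i+1}=g_i$ over $Z_i$. Start with $g_0=1$ and $Z_0=K_1$. Alternately add the next vertex of $\mG$, using the extension property, and the preimage of the next vertex of $K_1^e$. The limit is a scaled isomorphism $\theta\colon\mG\to K_1^e$ which fixes $K_1$. For $a\in A_{K_1}$, the map $\theta^{-1}a\theta$ is the pointwise limit of the elements $g_i^{-1}ag_i$, so it lies in $G$. This action, with the section pulled back by $\theta$, makes $K_1$ a frame.
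\end{proof}

Here is the basic example. Let $G_\Delta$ be the group of automorphisms of $\Delta^e$ which preserve the type of every branch, acting trivially on the factor $\R_{>0}$. It is complete by Lemma \ref{l:swap}. It contains $A(\Delta)$. It also contains the transposition of any two vertices with the same link, since a branch with more than one vertex contains both of them or neither. So two branches are equivalent exactly when they have the same boundary and the same type.

By Proposition \ref{p:prune}, every $\Gamma$ as in Definition \ref{d:cover}(1) is a frame for $G_\Delta$. In particular, the type of a branch $C$ of $\Gamma$ is the type of $B_C$.

\subsection{A common base}
\begin{prop}\label{p:nec}
If $\Gamma$ and $\Lambda$ are saturated and their groups are quasi-isometric, then they cover a common weighted graph $(\Delta,w)$, where $\Delta$ is an induced subgraph of $\Gamma$.
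\end{prop}
\begin{proof}
Take $\mG$ and $\mu$ from Section \ref{s:rigid}. Lift the action of $A(\Gamma)$ so that it preserves the section $1$, and that of $A(\Lambda)$ so that it preserves the section $\mu$. Let $G$ be the smallest complete group containing both. Then $\Gamma$ and $\Lambda$ are frames for $G$.

An equivalence class $\tau$ of branches with flat boundary $P$ is a union of $n(\tau)$ $\Gamma$--orbits, and also of $n'(\tau)$ $\Lambda$--orbits. For a section $t$ over $P^\perp$, Proposition \ref{p:density} allows us to write
\[\delta(\tau,t)=n(\tau)\prod_{v\in P^\perp}t(v)=n'(\tau)\prod_{v\in P^\perp}\frac{t(v)}{\mu(v)}.\]
The first expression is invariant under $A(\Gamma)$ and the second under $A(\Lambda)$. By Lemma \ref{l:swap}, the subgroup of $G$ preserving $\delta$ is complete. So $G$ preserves $\delta$.

Starting with $\Gamma$, apply Proposition \ref{p:prune} for as long as possible. Call the resulting frame $\Delta$ and its section $s$, and identify $\mG$ with $\Delta^e$. We claim that equivalent branches have the same type. It suffices to consider equivalent branches $B_C$ and $B_{C'}$, where $C\ne C'$ are branches of $\Delta$ with the same boundary $S$. Since the proposition no longer applies, $S^\perp\subseteq C\cup C'$. Neither branch contains all of $S^\perp$, so $S$ is split. Now $\Delta$ is saturated, because $\mG$ is. Hence one of $C,C'$ is a single vertex with link $S$, and then so is the other. This proves the claim.

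A branch with flat boundary has more than one vertex. So the classes $\tau$ above are precisely $\Delta$--orbits. By $A(\Delta)$--invariance, $\delta(\tau,s)$ depends only on the type of $\tau$, and we take it as the weight of that type. Then \eqref{e:weight} holds for $\Gamma$ with the function $s$, and for $\Lambda$ with the function $s/\mu$.

It remains to check Definition \ref{d:cover}(1). Some iterated double of $\Delta$ contains $\Gamma$. Let $K$ be any frame which properly contains $\Gamma$. Apply Lemma \ref{l:outside}, in the frame $\Gamma$, to a vertex of $K\setminus\Gamma$. We get distinct equivalent branches $B,B'$ at a vertex of $\Gamma$, both meeting $K$, with $B\cap\Gamma=\varnothing$. By Lemma \ref{l:comp} and the claim, $B\cap K$ and $B'\cap K$ are branches of $K$ with the same boundary and type. Pruning $B\cap K$ gives a smaller frame containing $\Gamma$. So finitely many prunings lead to $\Gamma$. The same argument applies to $\Lambda$.
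\end{proof}

\section{From extension graphs to quasi-isometries}\label{s:real}
In this section $\Gamma$ and $\Lambda$ are arbitrary finite graphs. We fix $N_0\ge1$. A quantity is \emph{bounded} if it has a bound computable from $\Gamma$, $\Lambda$, $N_0$ and the constant $N$ in the hypotheses.

\subsection{Marked isomorphisms}
A \emph{marked isomorphism} is a graph isomorphism $f\colon\gex\to\Lambda^e$, together with an affine map $\phi_v\colon\R\to\R$ of slope $\lambda_v\in[1/N_0,N_0]$ for each vertex $v$. We think of $\phi_v$ as carrying levels at $v$ to levels at $fv$. Group elements act on levels by translations. So marked isomorphisms can be inverted, and can be composed with group elements on either side.

A $\Gamma$--orbit of full components of $P$ is \emph{related} to a $\Lambda$--orbit of full components of $fP$ if $f$ sends some member of the first to a member of the second. We say that $f$ is \emph{balanced} at a flat separator $P$ if the branches with boundary $P$ can be divided into classes as follows. Each class consists of $n$ $\Gamma$--orbits, its image consists of $n'$ $\Lambda$--orbits, all $nn'$ pairs of these orbits are related, and
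\[n=n'\prod_{v\in P^\perp}\lambda_v.\]
At a separator which is not flat, every $f$ counts as balanced. The goal of this section is the following.

\begin{thm}\label{t:real}
If some marked isomorphism $\gex\to\Lambda^e$ is balanced at every separator, then $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric, with bounded constants.
\end{thm}

For $g\in A(\Gamma)$ and $x\in g\Gamma$, the marking tells us that the image of $g$ should lie near
\[W(g,x)=\{h\in Y_{fx}:\ell_{fx}(h)=\lfloor\phi_x(\ell_x(g))\rfloor\}.\]
This is a standard coset with direction $\lk(fx)$. For $R\subseteq\gex$, let $d_R$ be the part of the sum \eqref{e:dist} in $A(\Lambda)$ which is indexed by $fR$. We say that $h$ \emph{$N$--follows $g$ on $R$} if $d_R(h,W(g,x))\le N$ for all $x\in g\Gamma\cap R$.

\begin{lem}\label{l:follow}
Let $R$ and $fR$ be parabolic.
\begin{enumerate}
\item If $g$ spans $R$, and $h$ and $h'$ both $N$--follow $g$ on $R$, then $d_R(h,h')\le2N|\Gamma|$.
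\item Suppose that every chamber in a standard coset with direction $R$ is $N$--followed on $R$, and that the same holds for $f^{-1}$ and $fR$. Then following defines a quasi-isometry, with bounded constants, between standard cosets with directions $R$ and $fR$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Each $v\in R$ lies outside $\lk(x)$ for some $x\in g\Gamma\cap R$, since $R\cap R^\perp=\varnothing$.

(2) Only levels in $R$ and $fR$ are involved, so we may assume that $R=\gex$. Let $F(g)$ be a follower of $g$, and define $\bar F$ in the same way for $f^{-1}$. Suppose that $g$ and $g'$ are joined by an edge labeled $x$. The cosets $W(g,x)$ and $W(g',x)$ are boundedly close, which bounds the terms of $d(F(g),F(g'))$ outside $\lk(fx)$. For $y\in g\Gamma\cap\lk(x)$ we have $W(g,y)=W(g',y)$, so (1) bounds the remaining terms. Thus $F$ is Lipschitz, and so is $\bar F$.

For $x\in g\Gamma$, the point $F(g)$ is near $W(g,x)$. The map $\bar F$ sends $W(g,x)$ near the coset through $g$ with direction $\lk(x)$. Hence $\bar FF(g)$ is near this coset for every $x\in g\Gamma$, and as in (1) it is near $g$. The same holds for $F\bar F$.
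\end{proof}

\subsection{A local--to--global principle}
We say that $f$ is \emph{$N$--straight} at a separator $P$ if the following holds for $(f,P)$ and for $(f^{-1},fP)$. For every $g\in Y_P$ there is a chamber $h$ which $N$--follows $g$ on $P^\perp$, and which satisfies
\[d_{P^\perp}(h,\operatorname{gate}(fB))\le N\]
for every full component $B$ of $P$ which $g$ meets. Being straight or balanced at $P$ depends only on the restriction of $f$, with its markings, to a witness for $P$.

\begin{lem}\label{l:global}
Let $P=gS^e$ be parabolic, and suppose that $f$ is $N$--straight at every separator properly containing $P$.
\begin{enumerate}
\item If $x,y\in g\Gamma\cap P^\perp$ lie in the same component of $g\Gamma\setminus P$, then the distance from $W(g,x)$ to $W(g,y)$ is bounded.
\item If $P$ is not a split separator, or if $f$ is $N$--straight at $P$, then some chamber follows $g$ on $P^\perp$ with bounded constant.
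\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $g=1$, and we use downward induction on $|S|$. Part (2) follows from part (1) and the coarse Helly property, or else from the definition of straightness.

For (1), let $x\ne y$, and write $m_x(v)=\ell_{fv}(W(1,x))$ for $v\notin\lk(x)$. By \eqref{e:dist}, we must bound the sum of $|m_x(v)-m_y(v)|$ over the vertices $v\notin\lk(x)\cup\lk(y)$ at which $m_x(v)\ne m_y(v)$. For such a vertex, either $v\in\{x,y\}$ or $\st(v)$ separates $x$ from $y$. In both cases $\lk(v)$ contains $S$ and meets every path from $x$ to $y$. So $S_1=\Gamma\cap\lk(v)$ properly contains $S$.

Fix $S_1$, let $V$ be the set of these vertices $v$ with $\Gamma\cap\lk(v)=S_1$, and assume that $V\ne\varnothing$. Put $R=(S_1^e)^\perp$, so that $V\subseteq R$. By induction, some $h$ follows $1$ on $R$ with bounded constant. By symmetry in $x$ and $y$, it is enough to bound
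\begin{equation}\label{e:sum}
\sum_{v\in V}|m_x(v)-\ell_{fv}(h)|.
\end{equation}
This is immediate if $x\in R$. Otherwise, let $C$ be the component of $\Gamma\setminus S_1$ containing $x$. It misses $\st(v)$ for every $v\in V$. If $C$ contains a vertex $z\in R$, then $m_x=m_z$ on $V$, and again \eqref{e:sum} is bounded.

Suppose that $C$ misses $R$. Then $C$ is a branch of $\Gamma$, and $P_1=(\partial C)^e$ is a separator containing $P$. If $P_1=P$, then $C$ would contain $y$, contrary to the definition of $V$. So $f$ is $N$--straight at $P_1$. Let $h_1$ be the chamber which straightness provides for $g=1$. Since $R\subseteq P_1^\perp$, Lemma \ref{l:follow}(1) bounds $d_R(h,h_1)$. The direction of the gate of $B_C$ consists of conjugates of vertices of $C$, so it misses $R$. Hence $m_x(v)=\ell_{fv}(\operatorname{gate}(fB_C))$ for $v\in V$, and \eqref{e:sum} is at most $N+d_R(h,h_1)$.
\end{proof}

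\subsection{Straightening at one separator}
A \emph{modification} of $f$ at $P$ is a marked isomorphism which equals $f$ outside the full components of $P$, and which has the form $\gamma'f\gamma$ on each full component. Here $\gamma\in\langle P^\perp\rangle$ and $\gamma'\in\langle(fP)^\perp\rangle$ may depend on the component. These elements fix the vertices of $P$ and of $fP$, and preserve the levels at those vertices. So any choice of them defines a modification, provided that it induces a bijection on full components.

\begin{lem}\label{l:local}
Suppose that $f$ is balanced at $P$ and is $N$--straight at every separator properly containing $P$. Let $B_0$ be a full component of $P$. Then some modification of $f$ at $P$ equals $f$ on $B_0$ and is $N'$--straight at $P$, where $N'$ is bounded. If $P$ is flat, the modification does not change the slopes on the component containing $P^\perp$.
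\end{lem}
\begin{proof}
Let $X$ and $X'$ be the standard cosets, with directions $P^\perp$ and $(fP)^\perp$, which contain the gates. For each related pair of orbits, choose a component which $f$ sends from the first orbit to the second. Include $B_0$ among these choices.

We first treat the components which meet $P^\perp$. By Lemma \ref{l:global}(1), the coarse Helly property and Lemma \ref{l:follow}, the map $f$ induces a quasi-isometry with bounded constants from the gate of each such $B$ to the gate of $fB$. If $P$ is not split, there is just one such component, and its gate is $X$. We keep $f$ on it, and call the quasi-isometry $F\colon X\to X'$.

If $P$ is split, these gates are the pieces of free product decompositions of $X$ and $X'$. Apply Lemma \ref{l:free} to the quasi-isometries coming from the chosen components, prescribing the one for $B_0$ if $B_0$ meets $P^\perp$. This gives $F\colon X\to X'$. Wherever $F$ uses a copy $\gamma'\psi\gamma$, we use $\gamma'f\gamma$ on the corresponding component.

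In both cases, $F(g)$ follows $g$ on $P^\perp$ for the new map. It is also boundedly close to the gate of the image of each of these components which $g$ meets. The same holds for a coarse inverse of $F$.

The gates of the remaining full components are points, and each of their orbits is a copy of $X$ or of $X'$. We want a bijection $B\mapsto B'$ between them which only pairs members of related orbits, and such that $\operatorname{gate}(B')$ is boundedly close to $F(\operatorname{gate}(B))$. If $B_0$ is among them, we also want $B_0'$ to lie in the orbit of $fB_0$. By the marriage theorem for locally finite bipartite graphs, it suffices to check Hall's condition on both sides.

\emph{Case 1.} $P$ is not flat. Then two generators of $X'$ generate a free group, so taking the $1$--neighborhood of a finite set at least doubles its size. The same holds in $X$. Both $F$ and its coarse inverse have bounded fibers, and every orbit is related to some orbit. So Hall's condition holds for a bounded radius. After increasing the radius, it still holds when $B_0$ and a suitable partner are removed.

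\emph{Case 2.} $P$ is flat. Put $Q=P^\perp$. In level coordinates, $F$ is boundedly close to $\phi=\prod_{v\in Q}\phi_v$. Consider one class from the definition of balance. Assign to a branch with gate $t$ the box $\phi(t+[0,1]^Q)$ on the $\Gamma$ side, and the cube $t+[0,1]^Q$ on the $\Lambda$ side. Allow two branches to be paired when these sets meet. Any $k$ branches on either side cover a volume of at least $k\prod_v\lambda_v/n=k/n'$. Each orbit on the other side tiles $\R^Q$, so they meet at least $k$ branches of the other side. This is Hall's condition. All pairs of orbits in the class are related, so exchanging two nearby values takes care of $B_0$.

Realize each pair $B\mapsto B'$ by a map $\gamma'f\gamma$, where $\gamma B$ is the chosen component for that pair of orbits. The resulting modification is straight at $P$ with bounded constant. On $B_0$ it equals $\gamma'f$ for some $\gamma'$. Compose with $\gamma'^{-1}$ on all the full components.
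\end{proof}

\subsection{Straightening everywhere}
\begin{proof}[Proof of Theorem \ref{t:real}]
It is enough to make $f$ straight at every separator, with a bounded constant. We may then apply Lemma \ref{l:global}(2) with $P=\varnothing$, followed by Lemma \ref{l:follow}(2).

The \emph{height} of a separator is the largest size of a chain of separators properly containing it. It is at most $|\Gamma|$. Suppose inductively that $f$ is $N$--straight at heights less than $k$ and is balanced at all other heights. Let $N'\ge N$ be given by Lemma \ref{l:local}, for both $f$ and $f^{-1}$. Call a marked isomorphism \emph{admissible} if it is $N$--straight at heights less than $k$, is balanced at heights greater than $k$, and is either balanced or $N'$--straight at each separator of height $k$. We will find an admissible one which is $N'$--straight at all separators of height $k$.

\emph{Step 1. Applying Lemma \ref{l:local} at a separator $P$ of height $k$ preserves admissibility.} Let $P_1\not\subseteq P$ be a separator, and let $p\in P_1\setminus P$. On the witness $\st(p)$, the new map agrees with a single map $\gamma'f\gamma$. So at $P_1$ it has the properties which $f$ has at $\gamma P_1$, with the same constants.

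Now let $P_1\subsetneq P$. All full components of $P$ lie in one component of $\gex\setminus P_1$, so the bijection on the full components of $P_1$ is unchanged. If $P_1$ is flat, then so is $P$, and $P_1^\perp$ lies in the union of $P$ and the component containing $P^\perp$. So the slopes on $P_1^\perp$ are unchanged, and the new map is balanced at $P_1$.

\emph{Step 2. For a modification at $P$ and a separator $P_1\not\subseteq P$, either the map is unchanged on a witness for $P_1$, or a single changed component contains all but at most one of the full components of $P_1$.} If some $p\in P_1\setminus P$ lies outside the changed components, use $\st(p)$. If $P_1$ meets two components of $\gex\setminus P$, use $P$. Otherwise $P_1\setminus P$ lies in one changed component $B$. A full component of $P_1$ meets $B\cup P$, so it either lies in $B$ or meets $P$. If two of them met $P$, then every full component of $P$ would meet $P_1$. This is impossible, since only $B$ does.

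\emph{Step 3. Fixing one more vertex.} Say that a finite set $Z$ \emph{protects} a separator if it meets two of its full components. Suppose that $f$ is admissible and is $N'$--straight at each separator of height $k$ protected by $Z$. Given a vertex $x$, we arrange the same for $Z\cup\{x\}$ without changing $f$ on $Z$.

By Lemma \ref{l:finite}, only finitely many separators $P_1,\dots,P_r$ of height $k$ are protected by $Z\cup\{x\}$ and not by $Z$. Let $B_i$ be the full component of $P_i$ containing $x$. Order them so that $B_i\not\subseteq B_j$ for $i<j$. For $j=1,\dots,r$ in turn, if the map is not yet $N'$--straight at $P_j$, apply Lemma \ref{l:local} there, with $B_0$ the full component which meets $Z$.

The changed components miss $Z$. By Step 2, the modification at $P_j$ leaves a witness unchanged for each separator which is protected by $Z$ and is not contained in $P_j$. It also leaves a witness for $P_i$ unchanged when $i<j$. Otherwise a changed component would contain $B_i$, and so would be $B_j$, contrary to the ordering. This completes the step.

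\emph{Step 4. Passing to the limit.} All our conditions are symmetric in $f$ and $f^{-1}$. Start with $Z=\varnothing$, and apply Step 3 alternately to $f$ and to $f^{-1}$, running through the vertices of both graphs. The maps and their inverses stabilize on every vertex, so they converge to a marked isomorphism. Each separator $P_1$ is protected from some time on. After that time, every modification either leaves a witness for $P_1$ unchanged, or is made at a separator properly containing $P_1$. The latter happens only if $P_1$ has height greater than $k$, and by Step 1 it does not change the data defining balance at $P_1$. So the limit is admissible and is $N'$--straight at height $k$.
\end{proof}

\section{The classification and its consequences}
\subsection{Proof of the classification}
\begin{prop}\label{p:suf}
If $\Gamma$ and $\Lambda$ cover a common weighted graph, then $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric.
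\end{prop}
\begin{proof}
Let the weighted graph be $(\Delta,w)$. By Subsection \ref{ss:frames}, both $\Gamma$ and $\Lambda$ are frames for $G_\Delta$, so $\gex=\Delta^e=\Lambda^e$. Let $s$ and $s'$ be the two functions in \eqref{e:weight}, extended to $\Delta^e$ so as to be invariant under $A(\Gamma)$ and $A(\Lambda)$ respectively. Mark any $f\in G_\Delta$ with the slopes $\lambda_v=s'(fv)/s(v)$. These take finitely many values.

Let $P$ be a flat separator, and divide the branches with boundary $P$ into classes according to type. For each class, \eqref{e:weight} gives
\[n\prod_{v\in P^\perp}s(v)=n'\prod_{v\in P^\perp}s'(fv).\]
So $f$ is balanced at $P$ as soon as all pairs of orbits of the same type are related.

This last condition is open in $G_\Delta$ for the topology of pointwise convergence. It is also dense. Indeed, orbits are infinite, so any pair can be made related by swapping two branches which miss a given finite set. The group $G_\Delta$ is a closed subgroup of the symmetric group of a countable set. By the Baire category theorem, some $f\in G_\Delta$ is balanced at every separator. Now apply Theorem \ref{t:real}.
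\end{proof}

Theorem \ref{t:main} follows from Propositions \ref{p:sat}, \ref{p:nec} and \ref{p:suf}.

\begin{exmp}
Start with a triangle $u,v,z$. For each of its edges $e$, add two nonadjacent vertices $a_e,b_e$ adjacent to both ends of $e$. Join $a_e$ to $b_e$ by $n_e\ge1$ internally disjoint paths of length three. Let $\Delta$ be the graph with all $n_e=1$, and give it all weights equal to $1$. Each of these graphs arises from $\Delta$ by doubling along $u,v,z$ and pruning. The separator $\{a_e,b_e\}$ is flat, with $\{a_e,b_e\}^\perp=e$. If we set $s=1$ off the triangle, then \eqref{e:weight} reduces to
\[n_{uv}s(u)s(v)=n_{vz}s(v)s(z)=n_{uz}s(u)s(z)=1.\]
This system always has a positive solution, so all these groups are quasi-isometric. For $(n_{uv},n_{vz},n_{uz})=(2,1,1)$ the solution has $s(z)=\sqrt2$, which illustrates why we allow real values in Definition \ref{d:cover}.
\end{exmp}

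\subsection{Decidability}
\begin{proof}[Proof of Theorem \ref{t:alg}]
Saturations are computable, so we may assume that $\Gamma$ and $\Lambda$ are saturated. We run two procedures in parallel.

The first lists all induced subgraphs $\Delta\subseteq\Gamma$, and all pairs of sequences of doublings and prunings which lead from $\Delta$ to copies of $\Gamma$ and $\Lambda$. This is effective, since types are computable. For each pair, the logarithms of the equations \eqref{e:weight} form a linear system in $\log s$, $\log s'$ and $\log w$. The coefficients are $0$ and $\pm1$, and the constant terms are the logarithms of positive integers $n_i$. The system is solvable exactly when $\prod_in_i^{a_i}=1$ for every vector $(a_i)$ in an integral basis of the left kernel. So solvability can be tested. By Propositions \ref{p:nec} and \ref{p:suf}, this procedure finds a solvable system if and only if the groups are quasi-isometric.

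The sizes of these systems and the integers $n_i$ have bounds computable from $|\Gamma|$ and $|\Lambda|$. By Cramer's rule, a solvable system has a solution with a computable bound, and this gives a computable $N_0$ for the slopes in Proposition \ref{p:suf}. By Theorem \ref{t:real}, we can therefore compute $L$ with the following property. If the groups are quasi-isometric, then there are $L$--Lipschitz maps between them, in both directions, which preserve the identity and whose compositions move points by at most $L$.

The second procedure looks for a radius $r$ such that no pair of maps defined on the balls of radius $r$ satisfies these conditions wherever they make sense. For each $r$ this is a finite check. By K\"onig's lemma, such an $r$ exists if and only if the groups are not quasi-isometric.
\end{proof}

\subsection{Mutual embeddings}
We close with the conjecture of Casals-Ruiz \cite{CR}.

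\begin{cor}\label{c:embed}
If $A(\Gamma)$ and $A(\Lambda)$ are quasi-isometric, then $\Gamma$ is an induced subgraph of $\Lambda^e$ and $\Lambda$ is an induced subgraph of $\gex$. In particular, each group embeds in the other.
\end{cor}
\begin{proof}
By \cite{KK1}, if $K$ is a finite induced subgraph of $\Lambda^e$, then high powers of its vertices generate a copy of $A(K)$. Hence $K^e$ is an induced subgraph of $\Lambda^e$. In the notation of Proposition \ref{p:sat} and its proof, the new vertex $z$ can be realized in the extension graph as $u_2u_1u_2^{-1}$. By induction, $(\Lambda^+)^e$ is an induced subgraph of $\Lambda^e$. Proposition \ref{p:iso} gives $\Gamma\subseteq(\Gamma^+)^e\cong(\Lambda^+)^e$. The other embedding follows by symmetry.
\end{proof}

\end{document}
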